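\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\rv}[1]{\boldsymbol{#1}}
\newcommand{\ee}{\varepsilon}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\zo}{\{0,1\}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Exp}{\mathbb E}

\title{Explicit Hypergraph Samplers:\\
The Error of Independent Runs with Almost Optimal Randomness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

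\begin{abstract}
Running an algorithm with one-sided error $p$ on $k$ independent seeds from $[n]$
gives error $p^k$. Any method that reaches error $O(p^k)$ with $k$ runs needs about
$\lg n+k\lg(1/p)$ random bits, and a random hypergraph shows that this many are
enough. Known explicit methods either pay the term $k\lg(1/p)$ twice, which squares
the sparsity of the hypergraph, or use more runs. We remove this loss.

First, for fixed $p$ we construct explicit $k$-uniform hypergraphs that reduce the
error to $(1+1/k)p^k$ using
\[
\lg n+k\lg(1/p)+O(\sqrt{k\lg k})
\]
random bits. Thus the lower bound $\Omega(nk^{-1}\ee^{-1})$ of Alev and First on the
number of hyperedges needed for error $p^k+\ee$ is attained explicitly, up to a
factor $\ee^{-o(1)}$, for all $\ee\ge p^k/k$. Second, for every fixed $q>p$ we reach
error $q^k$ with $\lg n+k\lg(1/p)+O(1)$ random bits, in time polynomial in both
$\lg n$ and $k$.

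Our results give dispersers whose degree is optimal up to an additive constant and
whose entropy loss is sublinear. They also give explicit codes over an alphabet of
size $Q$ with relative distance $1-2/Q$ and rate $Q^{-1-o(1)}$, where concatenation
gives about $Q^{-2}$, and one-time authentication with asymptotically optimal keys.
Ta-Shma's almost optimal small-bias sets follow in one line.
\end{abstract}

\section{Introduction}

\subsection{Motivation and General Overview}

Consider a randomized algorithm with one-sided error $p$ whose seed is an element of
$[n]$. To lower its error, we run it on the $k$ vertices of a random hyperedge of a
hypergraph on $[n]$. The new algorithm fails exactly when the hyperedge is confined
to the set of bad seeds. It uses two resources: the number of runs $k$, and the
number of random bits, which is the logarithm of the number of hyperedges.

Alev and First \cite{AF26} studied the limits of this procedure. For large $n$ they
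showed that the error cannot drop below $p^k-o(1)$, and that error $p^k+\ee$ requires
$\Omega_p(nk^{-1}\ee^{-1})$ hyperedges. They also observed that expander walks, the
standard explicit construction, are far from this bound, and asked to close the gap
\cite[\S1.3]{AF26}.

In terms of a target error $2^{-\Delta}$, the lower bounds say that one needs
\[
k_0:=\frac{\Delta}{\lg(1/p)}\ \text{ runs}\qquad\text{and}\qquad
\text{about }\lg n+\Delta\ \text{ random bits},
\]
where $\lg=\log_2$. A random hypergraph meets both bounds, but it is of no use for
saving random bits. Explicit constructions meet either bound separately. To our
knowledge, every earlier explicit construction with $(1+o(1))k_0$ runs spends at
least $(2-o(1))\Delta$ bits on top of $\lg n$. This paper gives explicit constructions
that meet both bounds at once, up to lower-order terms.

\subsection{Generators and Confiners}

It is convenient to order the vertices of a hyperedge. A \emph{generator} with
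\emph{seed length} $s$ is a map $G:\zo^s\to[n]^k$. Its \emph{sparsity} is $2^s/n$.
We write $\mu(A)$ for the density of a set $A$ in its ground set. Random variables
are set in boldface, and $\rv\omega$ always denotes a uniformly random seed.

We call $G$ an \emph{$(\epsilon,p)$-confiner} if
\[
\Pr[G(\rv\omega)\in A_1\times\dots\times A_k]\le\epsilon
\qquad\text{whenever }\mu(A_1),\dots,\mu(A_k)\le p.
\]
The definition in \cite{AF26} concerns hypergraphs and only the case
$A_1=\dots=A_k$. When $n\ge k$, a confiner in our sense gives a $k$-uniform one in
theirs: enlarge each tuple to a set of exactly $k$ vertices. Since any
$\lfloor pn/k\rfloor$ tuples fit in a set of density at most $p$, every
$(\epsilon,p)$-confiner with $\epsilon<1$ satisfies
\begin{equation}\label{eq:lower}
2^s\ge\lfloor pn/k\rfloor\cdot\epsilon^{-1}.
\end{equation}

A family of generators is \emph{explicit} if $G(\omega)$ can be computed in time
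$\poly(\lg n)$ when the other parameters are fixed. This is the usual strong notion
for bounded-degree expanders. Subscripts in $O_p(\cdot)$ and $\poly_p(\cdot)$ list
the parameters on which the constants depend. Real parameters are assumed rational,
and we ignore the cost of arithmetic with them.

\subsection{Our Contributions}

\subsubsection{Matching Independent Runs}

\begin{theorem}[Simplified Version of Theorem~\ref{thm:main}]\label{thm:main-show}
Fix $p\in(0,1)$. For all $n$ and $k\ge2$ there is an explicit
$((1+1/k)p^k,\,p)$-confiner $G:\zo^s\to[n]^k$ with
\[
s\le\lg n+k\lg(1/p)+O_p(\sqrt{k\lg k}).
\]
Moreover, if $A_1,\dots,A_k\subseteq[n]$ all have density at least $p$, then
$\Pr[G(\rv\omega)\in A_1\times\dots\times A_k]$ is within a factor $1\pm1/k$ of
$\prod_i\mu(A_i)$.
\end{theorem}

The second assertion goes beyond error reduction. If an algorithm accepts with
probability between $p$ and $1-p$, then each of the $2^k$ possible sequences of
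answers has essentially the same probability as under independent runs.

In the parametrization of \cite{AF26} we get the following.

\begin{corollary}\label{cor:eps}
Fix $p\in(0,1)$. For $n\ge k$ and $p^k/k\le\ee\le1/4$ there is an explicit
$k$-uniform hypergraph $([n],E)$ in which every set of density at most $p$ confines
at most a $(p^k+\ee)$-fraction of the hyperedges, and
\[
|E|\le n\,\ee^{-1}\cdot2^{O_p\left(\sqrt{\lg(1/\ee)\lg\lg(1/\ee)}\right)}
=n\,\ee^{-1-o(1)}.
\]
\end{corollary}

\subsubsection{Polynomial Time in All Parameters}

Theorem~\ref{thm:main-show} uses small auxiliary objects found by exhaustive search.
The time for that search does not grow with $n$, but it is doubly exponential in a
power of $k$. Our second theorem removes this cost, at the price of an arbitrarily
small loss in the exponent.

\begin{theorem}\label{thm:poly}
Fix $0<p<q<1$. For every power of two $n$ and every $k$ there is a
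$(q^k,p)$-confiner $G:\zo^s\to[n]^k$, computable in time $\poly_{p,q}(\lg n,k)$, with
\[
s\le\lg n+k\lg(1/p)+O_{p,q}(1).
\]
\end{theorem}

\paragraph{Comparison to Earlier Constructions.}
The table lists the cost of reducing a fixed one-sided error $p$ to $2^{-\Delta}$,
for large $\Delta$. Here $\alpha>0$ is an arbitrary constant. Rows marked $\dagger$
use an exhaustive search whose cost depends only on $\Delta$ and $p$.
\begin{center}
\begin{tabular}{lll}
\hline
Method & Runs $k$ & Random bits\\
\hline
Lower bounds, $n\to\infty$ \cite{AF26} & $k_0$ & $\lg n+\Delta-\lg k-O(1)$\\
Random hypergraph (not explicit) & $k_0+O(1)$ & $\lg n+\Delta+O(\lg\Delta)$\\
\hline
Walks on blocks of seeds \cite{BGS98} & $(1+\alpha)k_0$ & $O_\alpha(\lg n)+(2+\alpha)\Delta$\\
Two-step sampling$^\dagger$, cf.\ \cite{NZ96,RVW00} & $k_0+O(1)$ & $\lg n+2\Delta+O(\lg\Delta)$\\
Linear-degree extractors \cite{Zuc07} & $O_\alpha(\Delta+\lg n)$ & $(1+\alpha)(\lg n+\Delta)$\\
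Zig-zag extractors$^\dagger$ \cite{RVW00} & $\poly(\Delta)$ & $\lg n+\Delta+O(\lg\Delta)$\\
\hline
Theorem~\ref{thm:main-show}$^\dagger$ & $k_0+O(1)$ & $\lg n+\Delta+O(\sqrt{\Delta\lg\Delta})$\\
Theorem~\ref{thm:poly} & $(1+\alpha)k_0$ & $\lg n+(1+\alpha)\Delta$\\
\hline
\end{tabular}
\end{center}

\begin{remark}\label{rem:walks}
For walks, the factor $2$ cannot be removed by a better analysis. Take the walks with
$2h$ steps in any $d$-regular graph, $d\ge2$, so the sparsity is $r=d^{2h}$. A ball
of radius $h$ has at most $2\sqrt r$ vertices. A union of
$\lfloor pn/(2\sqrt r)\rfloor$ balls therefore has density at most $p$, and it
confines every walk whose midpoint is one of the centers. So for large $n$, error
$\epsilon$ forces $r=\Omega_p(\epsilon^{-2})$.
\end{remark}

\subsubsection{The Ideas Behind Our Proofs}

Two-step sampling works as follows. A first seed selects a small \emph{pool} of
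vertices, in which the bad set almost always has the right density. A second seed
selects $k$ vertices from the pool by an optimal small generator. The first seed must
fail with probability $2^{-\Delta}$, which costs $\lg n+\Delta$ bits. The second
costs another $\Delta$ bits.

We make the same $\Delta$ bits do both jobs. The vertices are chosen in blocks of
$b$. Each block is drawn from its own pool using about $b\lg(1/p)$ fresh bits, and
that pool is a function of \emph{all the bits read so far}. Unlike a walk, the
process never forgets its past, so the obstruction of Remark~\ref{rem:walks} does not
arise.

The analysis counts bad histories in absolute terms. The pools can be assigned so
that only about $n$ histories of any given length receive a bad pool. After $j$ blocks
there are more than $np^{-jb}$ histories, so the probability of a bad pool decays as
fast as the probability $p^{jb}$ of still being confined. The early pools fail far
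more often than $2^{-\Delta}$. This does no harm, because a bad pool spoils only its
own block, and the next pool is chosen afresh.

The losses are $O(\lg k)$ bits per block and one block of slack. Balancing them gives
$\sqrt{k\lg k}$. For Theorem~\ref{thm:poly} we apply the same construction to build
its own small generators.

\subsubsection{Implications to Dispersers}

Call $F:\zo^s\times[k]\to[n]$ a \emph{disperser with deficiency $\Delta$ and coverage
$p$} if $\mu(F(X\times[k]))>p$ for every $X\subseteq\zo^s$ of size at least
$2^{s-\Delta}$. Its \emph{degree} is $k$, and its \emph{entropy loss} is
$(s-\Delta)+\lg k-\lg n$.

\begin{corollary}\label{cor:disp}
Fix $p\in(0,1)$. For all $n$ and $\Delta\ge2$ there is an explicit disperser with
deficiency $\Delta$, coverage $p$, degree $\Delta/\lg(1/p)+O_p(1)$ and entropy loss
$O_p(\sqrt{\Delta\lg\Delta})$.
\end{corollary}

By the bound $\epsilon\ge p^k-o(1)$ of \cite{AF26}, for large $n$ this degree is
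optimal up to the additive constant.

\subsubsection{Implications to Hashing and Codes}

Families of hash functions below are multisets, and $\rv h$ is a uniformly random
member.

\begin{theorem}\label{thm:hash}
For all $\nu,m\ge1$ there are families $\mathcal H$ of linear maps
$\FF_2^\nu\to\FF_2^m$ of each of the following kinds. The probability bounds hold for
all $u\ne0$ and all $z$.
\begin{enumerate}[(i)]
\item For $a\in(0,1]$ and $L=\lg(2m/a)$,
\[
\lg|\mathcal H|\le\lg\nu+m+O(\sqrt{mL}+L),\qquad
\bigl|\Pr[\rv h(u)=z]-2^{-m}\bigr|\le a2^{-m}.
\]
The maps are computable in time $\poly(\nu)$ for fixed $m$ and $a$.
\item For fixed $\alpha\in(0,1)$,
\[
\lg|\mathcal H|\le\lg\nu+m+O_\alpha(1),\qquad \Pr[\rv h(u)=z]\le2^{-(1-\alpha)m}.
\]
The maps are computable in time $\poly_\alpha(\nu,m)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:apps}
Fix $\alpha>0$.
\begin{enumerate}[(i)]
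\item For every $Q=2^m$ there is a polynomial-time constructible family of codes over
an alphabet of size $Q$ with relative distance at least $1-2/Q$ and rate
$Q^{-1-o(1)}$, where $o(1)$ refers to $Q\to\infty$.
\item Messages of $\nu$ bits have a polynomial-time one-time authentication scheme
with forging probability at most $\delta$ and key length
$\lg\nu+(2+\alpha)\lg(1/\delta)+O_\alpha(1)$.
\item There are $d$-disjunct (group testing) matrices with $N$ columns and
$O_\alpha(d^{2+\alpha}\lg N)$ rows, whose entries are computable in time
$\poly_\alpha(\lg N,\lg d)$.
\item For every $\delta>0$ there are $\delta$-biased multisets in $\FF_2^\nu$ of size
$\nu\,\delta^{-2-o(1)}$, constructible in time $\poly(\nu)$.
\end{enumerate}
\end{corollary}

The exponent in (i) is optimal by the Singleton bound. The algebraic-geometry bound
\cite{TVZ82} gives positive rate only for distance below $1-1/(\sqrt Q-1)$, and
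concatenation gives rate about $Q^{-2}$ at distance $1-O(1/Q)$.

In (ii), the coefficient $2$ is optimal \cite{GMS74}, and keys of about this length
were known to exist \cite{GN93}. The standard explicit schemes use about
$2\lg\nu+2\lg(1/\delta)$ or $\lg\nu+3\lg(1/\delta)$ bits; cf.\ \cite{BJKS93}.
For (iii), the construction of \cite{KS64} has $O(d^2\lg^2N)$ rows, and that of
\cite{PR11} has $O(d^2\lg N)$ rows but takes time $\poly(N)$. Part (iv) is Ta-Shma's
theorem \cite{TS17}. We include it only because our proof is different and short.

\subsubsection{Open Problems}

Our bounds are tight in the exponent only, and they are tight only for one-sided error.

\begin{problem}
Can the term $\sqrt{k\lg k}$ in Theorem~\ref{thm:main-show} be replaced by $\lg k$?
\end{problem}

\begin{problem}
For two-sided error, can an explicit generator match the error exponent of $k$
independent runs while using only $\lg n+(1+o(1))\Delta$ bits for error $2^{-\Delta}$?
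\end{problem}

\subsection{Relation to Other Works}

\paragraph{Error Reduction.}
Expander walks were introduced for this purpose in \cite{AKS87}; see \cite{AFWZ95} for
the confinement bounds and \cite{Gol11} for a survey. The gap that we close also
appears in \cite[\S11]{BGS98}. There, the soundness of a proof system is amplified with
about $\Delta$ extra bits by a randomized construction and with about $2\Delta$ extra
bits by an explicit one. Xun and Zuckerman \cite{XZ24} construct averaging samplers
with nearly optimal sample complexity and $\lg n+O(\Delta)$ bits. The case of fixed
$k$ and $\ee\to0$, which Corollary~\ref{cor:eps} does not cover, is a question about
hypergraph discrepancy; see \cite{RT24}.

\paragraph{Sources of the Ingredients.}
Sampling from a sample goes back to \cite{BR94,NZ96}. The use of extractors to pass
the eigenvalue bound is due to Wigderson and Zuckerman \cite{WZ99}.
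Lemma~\ref{lem:sampler} is a form of the high min-entropy extractor of Reingold,
Vadhan and Wigderson \cite{RVW00}. We give a direct proof, in the style of the
lossless expanders of \cite{CRVW02,Glw24}. The reductions in
Corollary~\ref{cor:apps} are standard. The new step is the product of
Section~\ref{sec:product} and its analysis.

\paragraph{Small-Bias Sets.}
The almost optimal constructions in \cite{TS17,CC25,HMZ26} analyze walks on expanders
spectrally, and the bias they reach is about the inverse square root of the sparsity.
Theorem~\ref{thm:main-show} needs error close to the inverse of the sparsity.

\subsection{Organization of the Paper}

Section~\ref{sec:prelim} collects the results that we cite. Section~\ref{sec:product}
defines and analyzes the product. Sections~\ref{sec:main} and~\ref{sec:poly} prove the
two main theorems, and Section~\ref{sec:apps} derives their implications.

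\section{Preliminaries}\label{sec:prelim}

\subsection{Tail Bounds}

We use the inequalities of Hoeffding and Bernstein in the following form.

\begin{fact}\label{fac:tail}
Let $\rv Z$ be the average of $D$ independent Bernoulli variables of mean $w$. For
$\zeta\in(0,1]$ and $\bar w\ge w$,
\[
\Pr[|\rv Z-w|>\zeta]\le2e^{-2\zeta^2D},\qquad
\Pr[|\rv Z-w|>\zeta\bar w]\le2e^{-\zeta^2\bar wD/3}.
\]
\end{fact}

The Margulis--Gabber--Galil graph on $\ZZ_m^2$ is generated by eight explicit affine
permutations, and its spectral expansion is at most $5\sqrt2/8<8/9$
\cite[Thm.~8.2]{HLW06}. The expander Chernoff bound \cite{Gil98}, in the form of
\cite[Thm.~1]{Hea08}, then gives the following.

\begin{fact}\label{fac:walk}
Let $\rv c_0$ be uniform in $\ZZ_m^2$, and obtain $\rv c_i$ from $\rv c_{i-1}$ by
applying an independent uniformly random one of the eight permutations. For every
$f:\ZZ_m^2\to[0,1]$ and $\zeta>0$,
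\[
\Pr\Bigl[\Bigl|\frac1J\sum_{i=1}^Jf(\rv c_i)-\Exp f\Bigr|>\zeta\Bigr]\le2e^{-\zeta^2J/36}.
\]
\end{fact}

\subsection{Averaging Samplers}

We record the \emph{number} of inputs on which a sampler fails, rather than their
fraction.

\begin{definition}
Let $S:X\to[n]^K$. For $x\in X$ and $A\subseteq[n]$ put
$A^x=\{h\in[K]:S(x)_h\in A\}$. We call $S$ an \emph{$(\eta,B)$-averaging sampler} if,
for every $A\subseteq[n]$, at most $B$ elements $x\in X$ satisfy
$|\mu(A^x)-\mu(A)|>\eta$.
\end{definition}

This property is preserved when $X$ is replaced by a subset. The next fact is needed
only for Theorem~\ref{thm:poly}.

\begin{fact}[{\cite[Cor.~7.3]{RVW00}; see also \cite[Thm.~6.1]{Gol11}}]\label{fac:rvw}
Fix $\alpha,\eta>0$. For every power of two $n$ and every sufficiently large integer
$\ell$ there is a map $S:\zo^\sigma\to[n]^K$, computable in time $\poly(\lg n,\ell)$,
with $\sigma\le\lg n+(1+\alpha)\ell$ and $K\le\poly(\ell)$, such that for every
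$A\subseteq[n]$ at most a $2^{-\ell}$-fraction of the inputs $x$ satisfy
$|\mu(A^x)-\mu(A)|>\eta$.
\end{fact}

Adding unused input bits, we may assume $\sigma\ge\lg n+\ell$. Thus $S$ is an
$(\eta,n2^{\alpha\ell})$-averaging sampler on at least $n2^\ell$ inputs. We may also
assume that $K$ is a power of two. Indeed, start with accuracy $\eta/2$ and repeat the
list of samples cyclically until its length is a power of two that is at least
$2K/\eta$. This changes each average by at most $\eta/2$.

\subsection{Small-Bias Sets}

A list $\xi_1,\dots,\xi_n\in\FF_2^\nu$ is \emph{$\zeta$-biased} if
$|\Exp_{\rv i}(-1)^{\langle\xi_{\rv i},u\rangle}|\le\zeta$ for all $u\ne0$. The
following is needed only for Theorem~\ref{thm:hash}.

\begin{fact}[\cite{NN93}]\label{fac:nn}
A $\zeta$-biased list in $\FF_2^\nu$ whose length is a power of two and at most
$\nu\cdot\poly(2/\zeta)$ can be constructed in time $\poly(\nu/\zeta)$.
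\end{fact}

\section{The Prefix Product}\label{sec:product}

Partition $[k]$ into consecutive blocks $I_1,\dots,I_t$ of sizes $b_1,\dots,b_t$, and
put $k_j=b_1+\dots+b_j$. Let $s_0,\dots,s_t$ be positive integers with sum $s$. The
product has two ingredients:
\begin{itemize}
\item an $(\eta,B)$-averaging sampler $S:X\to[n]^K$ with $|X|\ge2^s$;
\item generators $\Gamma_j:\zo^{s_j}\to[K]^{I_j}$ for $1\le j\le t$.
\end{itemize}
Number the elements of $X$ by positive integers. Identify a bit string $x$ of length
less than $s$ with the integer whose binary expansion is $1x$. Then $S$ is defined on
all such strings.

\begin{definition}
The \emph{prefix product} of $S$ and $\Gamma_1,\dots,\Gamma_t$ is the following
generator $G:\zo^s\to[n]^k$. Write $\omega=y_0y_1\cdots y_t$ with $y_j\in\zo^{s_j}$.
For $i\in I_j$,
\[
G(\omega)_i=S(y_0y_1\cdots y_{j-1})_h,\qquad\text{where }h=\Gamma_j(y_j)_i.
\]
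\end{definition}

Fix sets $A_1,\dots,A_k\subseteq[n]$. Let $\pi_j$ be the probability that
$G(\rv\omega)_i\in A_i$ for all $i\le k_j$, so that $\pi_0=1$. Put
\begin{equation}\label{eq:beta}
\beta_j=b_j\,B\cdot2^{-(s_0+\dots+s_{j-1})}.
\end{equation}

\begin{lemma}[Main Lemma]\label{lem:main}
Let $1\le j\le t$, $l\le1$ and $u\ge0$. Suppose that
\[
l\le\Pr\Bigl[\Gamma_j(\rv y_j)\in\prod_{i\in I_j}T_i\Bigr]\le u
\]
for all sets $T_i\subseteq[K]$ with $|\mu(T_i)-\mu(A_i)|\le\eta$, $i\in I_j$. Then
\[
l\,\pi_{j-1}-\beta_j\le\pi_j\le u\,\pi_{j-1}+\beta_j.
\]
\end{lemma}

\begin{proof}
Consider the prefixes $x=y_0\cdots y_{j-1}$. Such a prefix determines the first
$k_{j-1}$ outputs. Call it \emph{alive} if these lie in their respective sets $A_i$,
so a $\pi_{j-1}$-fraction of the prefixes is alive. Call it \emph{bad} if
$|\mu(A_i^x)-\mu(A_i)|>\eta$ for some $i\in I_j$. At most $b_jB$ prefixes are bad, so
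their fraction is at most $\beta_j$.

Given $x$, the string $\rv y_j$ is uniform, and the outputs in block $j$ lie in their
sets exactly when $\Gamma_j(\rv y_j)\in\prod_{i\in I_j}A_i^x$. If $x$ is not bad, this
has probability between $l$ and $u$. If $x$ is bad, it has probability between $0$ and
$1$, and hence between $l-1$ and $u+1$. Summing over the alive prefixes proves both
inequalities.
\end{proof}

\section{Confiners That Match Independent Runs}\label{sec:main}

The following theorem is uniform in all of its parameters.

\begin{theorem}\label{thm:main}
Let $n,k\ge1$, $p\in(0,1)$ and $a\in(0,1]$. Put $\lambda=\lg(1/p)$ and
$L=\lg(2k/(pa))$. There is a generator $G:\zo^s\to[n]^k$ with
\[
s\le\lg n+k\lambda+O\bigl(\sqrt{k\lambda L}+L\bigr)
\]
such that, for all $A_1,\dots,A_k\subseteq[n]$,
\begin{equation}\label{eq:main}
\Bigl|\Pr[G(\rv\omega)\in A_1\times\dots\times A_k]-\prod_{i=1}^k\mu(A_i)\Bigr|
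\le a\prod_{i=1}^k\max\{\mu(A_i),p\}.
\end{equation}
It is computable in time $\poly(\lg n)\cdot\exp\exp(\poly(k/(pa)))$.
\end{theorem}

In particular, $G$ is a $((1+a)p^k,p)$-confiner. Taking $a=1/k$ gives
Theorem~\ref{thm:main-show}. We construct the two ingredients of the product first.

\subsection{Small Generators}

\begin{lemma}\label{lem:gadget}
Let $K,b\ge1$ and $\theta,\zeta\in(0,1]$, and let $D\ge3(bK+1)/(\zeta^2\theta)$ be an
integer. There is a map $\Gamma:[D]\to[K]^b$ such that every box
$T_1\times\dots\times T_b\subseteq[K]^b$, of density $w$ say, satisfies
\[
\bigl|\Pr[\Gamma(\rv y)\in T_1\times\dots\times T_b]-w\bigr|\le\zeta\max\{w,\theta\}.
\]
\end{lemma}

\begin{proof}
Choose the $D$ values of $\Gamma$ independently and uniformly. By
Fact~\ref{fac:tail}, a fixed box violates the inequality with probability at most
$2e^{-\zeta^2\theta D/3}\le2e^{-bK-1}$. There are at most $2^{bK}$ boxes, and
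$2^{bK}\cdot2e^{-bK-1}<1$.
\end{proof}

\subsection{Averaging Samplers with Few Bad Inputs}

\begin{lemma}\label{lem:sampler}
For integers $n,\Delta\ge1$ and $\eta\in(0,1]$ there is an $(\eta,B)$-averaging sampler
$S:X\to[n]^K$ with
\[
|X|\ge n2^\Delta,\qquad K=O(\Delta^2\eta^{-4}),\qquad B=O(n\Delta\eta^{-3}).
\]
It is computable in time $\poly(\lg n)\cdot\exp\exp(O(\Delta\eta^{-2}))$.
\end{lemma}

\begin{proof}
Put $\zeta=\eta/3$ and $J=\lceil36(\Delta+3)/\zeta^2\rceil$.

\smallskip
\emph{The ground set.} If $n\ge8^J$, put $M=8^J$ and
$m=\lceil\sqrt{n/(\zeta M)}\rceil$. Otherwise put $M=n$ and $m=1$. Let
$V'=\ZZ_m^2\times[M]$ and $n'=|V'|$. In the first case $n/\zeta\le n'\le4n/\zeta$, and
in the second $n'=n$. Number the elements of $V'$, and let $\phi:V'\to[n]$ be reduction
modulo $n$. The fibers of $\phi$ differ in size by at most one. So in both cases
\begin{equation}\label{eq:phi}
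|\mu(\phi^{-1}(A))-\mu(A)|\le\zeta\qquad\text{for all }A\subseteq[n].
\end{equation}

\emph{The inner sampler.} Let $Z=[M2^\Delta]$. We claim that there is a
$(\zeta,M)$-averaging sampler $g:Z\to[M]^J$. Choose $g$ uniformly at random and fix
$T\subseteq[M]$. By Fact~\ref{fac:tail}, the elements of $Z$ fail for $T$
independently, each with probability at most $\tau=2e^{-\Delta-3}$. Hence the
probability that at least $M$ elements fail for some $T$ is at most
\[
2^M\binom{M2^\Delta}{M}\tau^M\le(2e\,2^\Delta\tau)^M\le(4e^{-2})^M<1.
\]
Since $M\le8^J$, exhaustive search finds $g$ in time $\exp\exp(O(J))$.

\smallskip
\emph{The construction.} Let $X=\ZZ_m^2\times Z$, so $|X|=n'2^\Delta\ge n2^\Delta$.
For $(c,z)\in X$, read the residue of $z$ modulo $8^J$ as a sequence of $J$ of the
eight permutations. Let $c_i(c,z)$ be the image of $c$ under the first $i$ of them.
Define $S(c,z)$ to be the list of the $K=J^2$ vertices
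\[
\phi\bigl(c_i(c,z),\,g(z)_h\bigr),\qquad i,h\in[J].
\]

\emph{The analysis.} Fix $A\subseteq[n]$. For $c\in\ZZ_m^2$ let
$T_c=\{v\in[M]:\phi(c,v)\in A\}$ and $f(c)=\mu(T_c)$. Then
$\Exp f=\mu(\phi^{-1}(A))$. By \eqref{eq:phi}, the density of $A$ in $S(c,z)$ is
within $3\zeta=\eta$ of $\mu(A)$ unless one of the following holds:
\begin{enumerate}[(a)]
\item the average of $f(c_i(c,z))$ over $i\in[J]$ differs from $\Exp f$ by more than
$\zeta$;
\item for some $i\in[J]$, the input $z$ of $g$ fails for the set $T_{c_i(c,z)}$.
\end{enumerate}
If $m=1$, then (a) never holds. Otherwise $8^J$ divides $|Z|$, so a uniform $(c,z)$
gives a random walk. By Fact~\ref{fac:walk}, (a) holds for at most
$2e^{-\Delta-3}|X|\le n'$ inputs.

For (b), fix $i$. The map $(c,z)\mapsto(c_i(c,z),z)$ is a bijection of $X$, because for
fixed $z$ it applies a permutation to $c$. For each value $c'$ of $c_i$, at most $M$
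values of $z$ fail for $T_{c'}$. So at most $m^2M=n'$ inputs satisfy (b) for this $i$.

In total, at most $(J+1)n'\le4(J+1)n/\zeta$ inputs fail.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\emph{Parameters.} Let $R=\lceil c_0k/(pa)\rceil$, where $c_0\ge8$ is an absolute
constant chosen below, and put $\gamma=1/R$. Apply Lemma~\ref{lem:sampler} with
$\Delta=R^2$ and $\eta=R^{-2}$. This gives an $(\eta,B)$-averaging sampler
$S:X\to[n]^K$ with $K\le R^{O(1)}$, where we may take $B$ with $n\le B\le nR^{O(1)}$.

Let
\[
b=\min\bigl\{k,\lceil\sqrt{kL/\lambda}\rceil\bigr\},\qquad t=\lceil k/b\rceil,
\]
and partition $[k]$ into $t$ blocks of sizes $b_j\le b$. Put
\[
s_0=\bigl\lceil\lg(bBR\,p^{-b})\bigr\rceil,\qquad
s_j=\bigl\lceil\lg\bigl(48(b_jK+1)R^2\,p^{-b_j}\bigr)\bigr\rceil\quad(1\le j\le t).
\]
Let $\Gamma_j$ be given by Lemma~\ref{lem:gadget} with $D=2^{s_j}$, $\theta=p^{b_j}$
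and $\zeta=\gamma/4$.

\smallskip
\emph{Seed length.} There is an absolute constant $c$, independent of $c_0$, such that
\begin{equation}\label{eq:seed}
s=s_0+\dots+s_t\le\lg n+k\lambda+b\lambda+c(t+1)\lg R.
\end{equation}
Since $b,t\le k$ and $\lambda\le\lg R$, this gives $s-\lg n\le(2+2c)k\lg R$. Choose
$c_0=\max\{8,2+2c\}$. Then $s\le\lg n+R^2$, so $|X|\ge2^s$ and the prefix product $G$
of $S$ and the $\Gamma_j$ is defined.

Moreover, $b\lambda\le\sqrt{k\lambda L}+L$, $t\le\sqrt{k\lambda/L}+1$ and $\lg R=O(L)$.
So \eqref{eq:seed} gives the claimed bound on $s$. Each $\Gamma_j$ is a table with at
most $2^{\poly(R)}$ bits and can be found by exhaustive search. Together with
Lemma~\ref{lem:sampler}, this gives the claimed running time.

\smallskip
\emph{One block.} Fix $A_1,\dots,A_k$, and write $\mu_i=\mu(A_i)$ and
$\bar\mu_i=\max\{\mu_i,p\}$. Put
\[
w_j=\prod_{i\in I_j}\mu_i,\qquad\bar w_j=\prod_{i\in I_j}\bar\mu_i,\qquad
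P_j=w_1\cdots w_j,\qquad\bar P_j=\bar w_1\cdots\bar w_j.
\]
Let $T_i\subseteq[K]$ satisfy $|\mu(T_i)-\mu_i|\le\eta$ for $i\in I_j$, and let
$w=\prod_{i\in I_j}\mu(T_i)$. Expanding the product and using
$k\eta/p\le\gamma/8$, we get
\[
|w-w_j|\le\prod_{i\in I_j}(\bar\mu_i+\eta)-\prod_{i\in I_j}\bar\mu_i
\le\bar w_j\bigl((1+\eta/p)^k-1\bigr)\le\frac{\gamma}{4}\,\bar w_j.
\]
In particular, $\max\{w,p^{b_j}\}\le2\bar w_j$. By the choice of $\Gamma_j$,
\[
\Bigl|\Pr\Bigl[\Gamma_j(\rv y_j)\in\prod_{i\in I_j}T_i\Bigr]-w_j\Bigr|
\le\frac\gamma4\cdot2\bar w_j+\frac\gamma4\,\bar w_j\le\gamma\bar w_j.
\]
Next, $2^{s_0}\ge bBRp^{-b}$ and $2^{s_i}\ge p^{-b_i}$ for $i\ge1$. So
\eqref{eq:beta} gives
\[
\beta_j\le\gamma\,p^{\,b+k_{j-1}}\le\gamma\,p^{k_j}\le\gamma\bar P_j.
\]
Lemma~\ref{lem:main}, with $l=w_j-\gamma\bar w_j$ and $u=w_j+\gamma\bar w_j$, now yields
\begin{equation}\label{eq:rec}
|\pi_j-w_j\pi_{j-1}|\le\gamma\bar w_j\pi_{j-1}+\gamma\bar P_j.
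\end{equation}

\emph{All blocks.} Let $e_j=|\pi_j-P_j|/\bar P_j$, so that $e_0=0$. We have
$\pi_{j-1}\le(1+e_{j-1})\bar P_{j-1}$ and $w_j\le\bar w_j$. Thus \eqref{eq:rec} implies
\[
e_j\le e_{j-1}+\gamma(1+e_{j-1})+\gamma,
\qquad\text{i.e.,}\qquad e_j+2\le(1+\gamma)(e_{j-1}+2).
\]
Since $t\gamma\le k/R\le a/8$, it follows that
$e_t\le2((1+\gamma)^t-1)\le4t\gamma\le a$. This is \eqref{eq:main}. \qed

\section{Confiners in Polynomial Time}\label{sec:poly}

Let $\lg^{(i)}k$ denote the $i$-fold iterated logarithm, where every value below $2$
is replaced by $2$. Let $\mathcal S_i$ be the following statement.

\begin{quote}
For all $0<p<q<1$ there is $C\ge0$ such that, for every power of two $n$ and every
$k$, there is a $(q^k,p)$-confiner $\zo^s\to[n]^k$ with $s\le\lg n+k\lg(1/p)+C$ that
is computable in time
\[
\poly_{p,q}(\lg n,k)\cdot\exp\exp\bigl((\lg^{(i)}k)^C\bigr).
\]
\end{quote}

\begin{lemma}\label{lem:base}
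$\mathcal S_0$ holds.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:main} with $p'=(p+q)/2$ in place of $p$ and with $a=q/p'-1$,
which lies in $(0,1)$. The confinement probability is at most $(1+a)p'^k\le q^k$. The
seed length is $\lg n+k\lg(1/p')+O_{p,q}(\sqrt{k\lg(2k)})$. As $p'>p$, this is at most
$\lg n+k\lg(1/p)+O_{p,q}(1)$.
\end{proof}

\begin{lemma}\label{lem:step}
$\mathcal S_i$ implies $\mathcal S_{i+1}$.
\end{lemma}

\begin{proof}
Fix $p<q$. Constants in this proof may depend on $p$, $q$ and $i$. By
Lemma~\ref{lem:base}, we may assume that $k$ exceeds any such constant.

\smallskip
\emph{Parameters.} Choose $p<p'<q'<q$, and put $\lambda=\lg(1/p)$ and
$\lambda'=\lg(1/p')$. Fix $\alpha>0$ with
\begin{equation}\label{eq:alpha}
\alpha(1+\lambda)<\lambda-\lambda'.
\end{equation}
Apply Fact~\ref{fac:rvw} with this $\alpha$, with $\eta=p'-p$ and with
$\ell=\lceil k\lambda\rceil$. This gives an $(\eta,B)$-averaging sampler $S:X\to[n]^K$
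in which $K\le\poly(k)$ is a power of two, $|X|\ge n2^{k\lambda}$ and
$B=n2^{\alpha\ell}$.

Let $C$ be the constant given by $\mathcal S_i$ for the pair $(p',q')$, and put
\[
b=\lceil(\lg K+C+1)/\alpha\rceil=O(\lg k).
\]
Partition $[k]$ into blocks of sizes $b_j$ with $b\le b_j<2b$. Let $\Gamma_j$ be the
$(q'^{\,b_j},p')$-confiner with $b_j$ outputs in $[K]$ given by $\mathcal S_i$. Adding
unused bits, take its seed length to be $s_j=\lceil\lg K+b_j\lambda'+C\rceil$. Then
\begin{equation}\label{eq:sj}
b_j\lg(1/q')\le s_j\le(\lambda'+\alpha)b_j.
\end{equation}
Finally, put $s_0=\lceil\lg(kB\,q'^{-2b})\rceil$.

\smallskip
\emph{Seed length.} By \eqref{eq:sj} and \eqref{eq:alpha}, for large $k$,
\[
s\le\lg n+\alpha\lambda k+O(\lg k)+(\lambda'+\alpha)k\le\lg n+k\lambda.
\]
So $|X|\ge2^s$, and the prefix product $G$ is defined.

\smallskip
\emph{Confinement.} Let $A_1,\dots,A_k$ have density at most $p$. The sets $T_i$ in
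Lemma~\ref{lem:main} then have density at most $p'$, so the lemma applies with $l=0$
and $u=q'^{\,b_j}$. By \eqref{eq:beta} and \eqref{eq:sj},
\[
\beta_j\le\frac{b_j}{k}\,q'^{\,2b+k_{j-1}}\le\frac{b_j}{k}\,q'^{\,k_j}.
\]
Therefore
\[
\frac{\pi_j}{q'^{\,k_j}}\le\frac{\pi_{j-1}}{q'^{\,k_{j-1}}}+\frac{b_j}{k}.
\]
Summing over $j$ gives $\pi_t\le2q'^{\,k}$, which is at most $q^k$ for large $k$.

\smallskip
\emph{Time.} Computing $G$ takes at most $k$ evaluations of $S$ and at most $k$
evaluations of the $\Gamma_j$. Since $b_j=O(\lg k)$, we have
$\lg^{(i)}b_j=O(\lg^{(i+1)}k)$. This gives the time bound in $\mathcal S_{i+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
By Lemmas~\ref{lem:base} and~\ref{lem:step}, $\mathcal S_3$ holds. For every constant
$C$ we have $(\lg^{(3)}k)^C=o(\lg\lg k)$, and so
$\exp\exp((\lg^{(3)}k)^C)=k^{o(1)}$.
\end{proof}

\section{Proofs of the Implications}\label{sec:apps}

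\begin{proof}[Proof of Corollary~\ref{cor:eps}]
Let $k'$ be the least positive integer with $2p^{k'}\le\ee$. Then
$p^{-k'}\le2/(p\ee)$ and $k'=O_p(\lg(1/\ee))$.

If $k'\le k$, apply Theorem~\ref{thm:main} with $k'$ outputs and $a=1$. The
confinement probability is at most $\ee$. If $k'>k$, apply it with $k$ outputs and
$a=1/k$. The confinement probability is then at most $p^k+p^k/k\le p^k+\ee$.

In both cases the number of outputs is at most $k'$ and $L=O_p(\lg\lg(1/\ee))$, which
gives the bound on $|E|$. Finally, enlarge each tuple to a set of $k$ vertices.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:disp}]
Apply Theorem~\ref{thm:main} with $a=1$ and $k=\lceil(\Delta+2)/\lg(1/p)\rceil$, and put
$F(\omega,i)=G(\omega)_i$. A set of density at most $p$ confines at most
$2p^k2^s<2^{s-\Delta}$ seeds. So it cannot contain $F(X\times[k])$ when
$|X|\ge2^{s-\Delta}$. The bound on $s$ gives the entropy loss.
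\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hash}]
Let $\xi_1,\dots,\xi_n$ be the $\zeta$-biased list of Fact~\ref{fac:nn}, and let $G$ be
a generator with $m$ outputs in $[n]$. For a seed $\omega$ define
\[
h_\omega(u)=\bigl(\langle\xi_{G(\omega)_1},u\rangle,\dots,\langle\xi_{G(\omega)_m},u\rangle\bigr).
\]
Fix $u\ne0$ and $z$, and let $A_i=\{v\in[n]:\langle\xi_v,u\rangle=z_i\}$. Then
$|\mu(A_i)-\frac12|\le\zeta/2$, and $h_\omega(u)=z$ exactly when
$G(\omega)\in A_1\times\dots\times A_m$.

For (i), take $\zeta=a/(8m)$, so that $\lg n\le\lg\nu+O(L)$. Let $G$ be given by
Theorem~\ref{thm:main} with $p=1/2$ and accuracy $a/4$. Both products in
\eqref{eq:main} are within a factor $1\pm a/4$ of $2^{-m}$. So the total error is at
most $\bigl(\frac a4+\frac a4(1+\frac a4)\bigr)2^{-m}\le a2^{-m}$.

For (ii), choose constants $\zeta>0$ and $q$ with
$p:=(1+\zeta)/2<q\le2^{-(1-\alpha)}$, and let $G$ be given by Theorem~\ref{thm:poly}.
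Here $\lg n\le\lg\nu+O_\alpha(1)$ and $\lg(1/p)<1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
(i) Use Theorem~\ref{thm:hash}(i) with $a=1$, and encode $u$ as
$(h(u))_{h\in\mathcal H}$. By linearity, two codewords agree in at most a
$2/Q$-fraction of the positions. The rate is
$\nu/(m|\mathcal H|)\ge Q^{-1}2^{-O(\sqrt{m\lg(2m)})}$.

(ii) Use Theorem~\ref{thm:hash}(ii) with a constant $\alpha'$ such that
$2/(1-\alpha')\le2+\alpha$, and with the least $m$ such that
$2^{-(1-\alpha')m}\le\delta$. The key is a uniform pair
$(\rv h,\rv z)\in\mathcal H\times\FF_2^m$, and the tag of $u$ is $\rv h(u)+\rv z$. One
tag is independent of $\rv h$. Forging a tag for $u'\ne u$ therefore amounts to
guessing $\rv h(u+u')$, which succeeds with probability at most $\delta$. The key
length is $\lg\nu+2m+O_\alpha(1)$.

(iii) Use the family from (ii) with $\nu=\lceil\lg N\rceil$ and $\delta=1/(d+1)$. As in
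\cite{KS64}, index the rows by $\mathcal H\times\FF_2^m$, and let column $u$ have
support $\{(h,h(u)):h\in\mathcal H\}$. Each support has size $|\mathcal H|$, and two of
them meet in fewer than $|\mathcal H|/d$ rows. So no support is covered by $d$ others,
which is the definition of $d$-disjunctness. The number of rows is
$O_\alpha(\nu4^m)=O_\alpha(d^{2+\alpha}\lg N)$.

(iv) Use Theorem~\ref{thm:hash}(i) with $a=1$ and $m=\lceil\lg(2/\delta)\rceil$. Take
the $2^m|\mathcal H|$ linear forms $u\mapsto\langle z,h(u)\rangle$. Their bias at
$u\ne0$ equals $\Pr[\rv h(u)=0]$, which is at most $\delta$.
\end{proof}

\end{document}
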